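\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\UW}{\operatorname{UW}}
\newcommand{\FR}{\operatorname{FillRad}}

\begin{document}

\noindent{\Large\bfseries Thin surfaces with wide pants}

\vspace{0.5cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract.}
Gromov showed that a surface which maps to a graph with small fibers has small filling radius. We show that the converse is false, even for closed orientable hyperbolic surfaces. We construct explicit surfaces, of arbitrarily large genus $g$, whose filling radius is $O(\log\log g)$ and whose Urysohn width is at least a power of $\log g$. Each of their pants decompositions contains a curve whose diameter is at least that same power.

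\section{Introduction}

By a theorem of Bers \cite{Bers}, a closed hyperbolic surface can be cut into pants along curves whose lengths are controlled by the genus $g$. This has been quantified in many ways, recently by Parlier \cite{Parlier}, who bounds the total length by a multiple of $(g\log g)^{3/2}$. It is harder to say what forces the curves to be long on a given surface, and essentially two mechanisms are known. The first is that the surface is large, as are Buser's hairy tori \cite{Buser} and the surfaces of Buser and Sarnak \cite{BuserSarnak}. Largeness of this kind is measured by Gromov's filling radius $\FR(X)$. The second is the counting argument of Guth, Parlier and Young \cite{GPY}, which applies to random surfaces and gives no explicit example.

Curves can also be measured by their diameter. The counting argument then has no grip, because a set of small diameter can contain infinitely many simple closed geodesics. The relevant invariant is now the Urysohn width $\UW(X)$, which records how small the diameters of the fibers of a map from $X$ to a graph can be. It is the counterpart, for diameters, of Guth's question about lengths of fibers \cite{GuthICM}, and Chambers \cite{Chambers} used it to find pants decompositions whose curves have diameter $O(\sqrt g)$.

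For diameters, one might expect largeness to be the only obstruction. Gromov \cite[Appendix 1]{Gromov} proved, for manifolds of any dimension and their codimension one width, that
\[
\FR(X)\leq \tfrac12 \UW(X),
\]
and there are several reasons to believe in a reverse inequality. On spheres it holds with a universal constant, and in genus $g$ with a constant linear in $g$. This follows from the work of Guth \cite{GuthLip}. The bounds on the filling radius in terms of volume \cite{Gromov} and of volumes of balls \cite{GuthBalls} were later shown to hold for the width as well \cite{GuthWidth,Papasoglu}. And Nabutovsky, Rotman and Sabourau \cite{NRS} proved that a manifold of small filling radius is swept out, in a homological sense, by short graphs. To our knowledge, it has remained open whether the two invariants are comparable on orientable surfaces, independently of the genus.

Our main result is that they are not.

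\begin{theorem}\label{thm:widthintro}
There exist closed orientable hyperbolic surfaces $X$, of arbitrarily large genus $g$, such that
\[
\FR(X)\leq 56\log\log g \qquad\text{and}\qquad \UW(X)\geq (\log g)^{1/18}.
\]
\end{theorem}

So the width of a hyperbolic surface can be exponential in its filling radius. The filling radius is taken with integer coefficients, and so the same is true with any coefficients. The proof also applies to cut systems, that is to families of $g$ disjoint simple closed curves with connected complement.

\begin{theorem}\label{thm:cutintro}
On the same surfaces, every cut system, and hence every pants decomposition, contains a curve of diameter at least $(\log g)^{1/18}$.
\end{theorem}

The curves are not required to be geodesic. The surfaces are explicit: they are tiled by regular right-angled polygons, indexed by a finite group of matrices.

The closest earlier examples are Guth's surfaces of large width and small hypersphericity \cite{GuthLip}, and the surfaces of Balitskiy and Berdnikov \cite{BB}, which have large width although all their unit balls have small width. The usual way to bound the width from below is to find a Lipschitz map, to a space with large contractible balls, under which the fundamental class survives. This also bounds the filling radius from below, so a different obstruction is needed here.

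Here is the idea. Our surface is the boundary of a singular $3$-manifold made of cubes, all of whose edges lie on the surface. This makes the filling radius small. There are, however, many more cubes than edges. If the surface could be cut into small pieces, then disks bounded by the cutting curves would chop the filling into finite chunks, and to do so they would have to use a definite proportion of its squares. But disjoint curves on a surface are forced to travel together. We show that they can all be filled in using one common stock of triangles, whose size is the complexity of the surface times a logarithm, however long the curves may be (Lemma \ref{lem:triangles}). That is not enough.

These examples do not improve the known bounds on Bers' constants as functions of the genus, and we have not tried to optimize the exponent $1/18$. Two questions are left open: whether the ratio $\UW/\FR$ is always bounded by a power of $\log g$, and whether there are hyperbolic surfaces of bounded filling radius and unbounded width.

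\section{Preliminaries}

\subsection{Definitions and notation}

Throughout, $X$ is a closed connected orientable hyperbolic surface of genus $g$, diameters of subsets are measured with the distance of $X$, and $\log$ is the natural logarithm. A \emph{multicurve} is a finite family of disjoint smooth simple closed curves, which may be trivial or parallel. Its \emph{pieces} are the compact connected surfaces obtained by cutting $X$ along it.

The \emph{Urysohn width} $\UW(X)$ is the infimum of the numbers $w$ for which there is a continuous map from $X$ to a graph with all fibers of diameter at most $w$. The map $\iota(x)=d(x,\cdot)$ embeds $X$ isometrically in $L^\infty(X)$. The \emph{filling radius} $\FR(X)$ is the infimum of the numbers $r$ such that the integral fundamental class of $X$ vanishes in the $r$-neighborhood of $\iota(X)$.

We will use right-angled Coxeter groups. Let $L$ be a finite simplicial complex which is \emph{flag}, meaning that pairwise adjacent vertices always span a simplex. The associated group $W$ has one generator of order two for each vertex of $L$, and the remaining relations say that adjacent generators commute. Word length is denoted by $|w|$. The \emph{Davis complex} $\widetilde K$ is the cube complex with vertex set $W$ which has one cube for each coset $w\langle\sigma\rangle$, where $\sigma$ is a simplex of $L$. We call $\sigma$ the \emph{type} of the cube. The $1$-skeleton of $\widetilde K$ is the Cayley graph of $W$. The following standard facts can be found in \cite{Davis}.

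\begin{enumerate}
\item[(C1)] The complex $\widetilde K$ is contractible.
\item[(C2)] A non-empty word which represents the identity contains a subword $sxs$, where $s$ is a generator and all letters of the (possibly empty) word $x$ are adjacent to $s$.
\item[(C3)] A coset $w\langle\sigma\rangle$ has a unique shortest element. If this element is $w$, then $|wx|=|w|+|x|$ for all $x\in\langle\sigma\rangle$.
\item[(C4)] Call a generator $s$ a \emph{descent} of $w$ if $|ws|<|w|$. Two distinct descents of an element are adjacent in $L$.
\item[(C5)] The group $W$ acts faithfully on the free abelian group with basis $(e_s)$ as follows. We have $s(e_s)=-e_s$, and for $t\neq s$ we have $s(e_t)=e_t$ if $t$ is adjacent to $s$, and $s(e_t)=e_t+2e_s$ if it is not.
\end{enumerate}

\subsection{Useful lemmas}

We first translate width into a statement about curves.

\begin{lemma}\label{lem:width}
If $\UW(X)<D$, there is a multicurve all of whose pieces have diameter less than $D$.
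\end{lemma}

\begin{proof}
Take a map from $X$ to a finite metric graph, with fibers of diameter less than some $D'<D$. By compactness, there is $\varepsilon>0$ such that two points whose images are within $3\varepsilon$ of each other are at distance at most $D'$. Approximate the map to within $\varepsilon$ by a piecewise linear one, and choose finitely many regular values, interior to edges, which cut the graph into sets of diameter at most $\varepsilon$. Their preimage is a closed $1$-manifold whose pieces have diameter at most $D'$. It only remains to smooth it.
\end{proof}

For the next two lemmas, let $\DD$ be a finite family of disjoint closed disks in $X$, and let $\Gamma$ be a multicurve transverse to their boundaries. The \emph{itinerary} of a curve $\gamma\in\Gamma$ is the cyclic word which lists the disks that $\gamma$ visits, consecutive visits to the same disk being recorded only once. A \emph{turn} is a triple $(a,b,c)$ of distinct disks, considered up to reversal, which appear consecutively in the itinerary of some curve of $\Gamma$. We call $b$ its \emph{middle}.

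A turn can be taken any number of times, but there are few different turns. The reason is the familiar one which underlies the theorem of Birman and Series \cite{BirmanSeries}.

\begin{lemma}\label{lem:turns}
There are at most $24g+9|\DD|$ turns.
\end{lemma}

\begin{proof}
Let $S$ be the complement of the interiors of the disks. A \emph{passage} is a component of $\Gamma\cap S$ which joins two different boundary circles of $S$. Passages are disjoint essential arcs, so they fall into $m\leq 6g+3|\DD|$ isotopy classes, where endpoints are allowed to slide along $\partial S$.

The passages of a given class lie side by side in a rectangle with two opposite sides on $\partial S$, and the rectangles of different classes can be taken disjoint. A component of $\Gamma\cap S$ which lies between two neighboring passages of the class is either closed or has both its endpoints on the same side of the rectangle. So we can draw an arc across the rectangle which meets each passage of the class once and is otherwise disjoint from $\Gamma$. We call it the \emph{gate} of the class.

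Join two distinct gates by an edge if some curve of $\Gamma$ crosses them consecutively. This defines a simple graph with $m$ vertices. It embeds in $X$: keep one subarc of $\Gamma$ for each edge, and contract each gate to a point. By Euler's formula, it has at most $3m+6g\leq 24g+9|\DD|$ edges.

A turn $(a,b,c)$ comes from a passage from $a$ to $b$, the next passage along the curve being from $b$ to $c$. Their gates are distinct because $a\neq c$, so they form an edge of the graph, and this edge determines the turn.
\end{proof}

Now think of $\DD$ as the vertex set of a simplex, and consider its chains with coefficients in $\Z/2$. We set $[a,a]=0$. A curve $\gamma$ with itinerary $(a_1,\dots,a_l)$ defines a cycle
\[
z(\gamma)=[a_1,a_2]+[a_2,a_3]+\dots+[a_l,a_1],
\]
which is zero if $\gamma$ meets at most one disk. A \emph{triangle} is a set of three disks.

The following lemma is the key to the paper. Its bound depends neither on the number of curves nor on their lengths. The harmonic sum in the proof is the one familiar from incremental constructions in computational geometry \cite{Seidel}.

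\begin{lemma}\label{lem:triangles}
Suppose that the disks are colored with $k$ colors, so that no curve of $\Gamma$ meets two different disks of the same color. Then there is a set $\TT$ of at most
\[
(24g+9|\DD|)\log k
\]
triangles with the following property. For every $\gamma\in\Gamma$, the cycle $z(\gamma)$ is the boundary of a sum of triangles of $\TT$, all of whose vertices are met by $\gamma$.
\end{lemma}

\begin{proof}
Set $t=24g+9|\DD|$. We discard the colors one at a time, and at each stage we take itineraries with respect to the disks which remain.

Suppose $j\geq 2$ colors remain. By Lemma \ref{lem:turns}, applied to the remaining disks, there are at most $t$ turns. So there is a color such that at most $t/j$ turns have a middle of that color. We add these turns to $\TT$, as triangles, and discard the disks of that color.

Consider the effect on a curve $\gamma$. It meets at most one discarded disk, say $b$. If it meets none, or if $b$ is the only letter of its itinerary, its cycle does not change. Otherwise, each occurrence of $b$ lies between two letters $a$ and $c$ which are not discarded, and erasing it changes the cycle by
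\[
[a,b]+[b,c]+[a,c].
\]
This is zero if $a=c$. If $a\neq c$, it is the boundary of one of the triangles just added, and $\gamma$ meets its three vertices. Merging repeated letters afterwards does not affect the cycle.

When one color remains, every curve meets at most one disk and all the cycles are zero. The number of triangles used is at most $\sum_{j=2}^k t/j\leq t\log k$.
\end{proof}

\section{Surfaces with crowded fillings}

The construction depends on a prime $p\geq 7$ and an integer $D\geq 1$. In the end we will take $D$ close to $p^{1/4}$.

\subsection{The construction}

We need a flag triangulation of a surface with boundary, with all of its vertices on the boundary and with many more triangles than vertices. We start from the Farey tessellation modulo $p$, which is the classical triangulation of the modular curve of level $p$.

Let $F$ be the flag complex whose vertices are the non-zero vectors of $\F_p^2$ up to sign, two of them being adjacent if their determinant is $\pm1$. The neighbors of $(1,0)$ are the vertices $(a,1)$, and $(a,1)$ is adjacent to $(b,1)$ exactly when $a-b=\pm1$. As $\mathrm{SL}_2(\F_p)$ acts transitively on the vertices, the neighbors of any vertex induce a cycle of length $p$. So $F$ is a closed surface, and no four of its vertices are pairwise adjacent.

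This surface is connected, since a vertex $(x,y)$ with $y\neq 0$ is adjacent to some $(a,1)$, and $(x,0)$ is adjacent to $(0,1/x)$. It is also orientable. Indeed, a triangle has representatives with $u+v+w=0$, unique up to a common sign, and we order them cyclically so that $\det(u,v)=1$. The other triangle on the edge $uv$ is then $(v,-u,u-v)$, which runs along that edge in the opposite direction.

Cut $F$ open along a spanning tree, and call the result $L$. It is a connected oriented triangulated surface. Its boundary is a single cycle, which passes once through each vertex. As $F$ has $(p^2-1)/2$ vertices, the numbers $n$ of vertices and $f$ of triangles of $L$ are
\begin{equation}\label{eq:nf}
n=p^2-3,\qquad f=\frac{p(p^2-1)}{6}\geq\frac{p\,n}{6}.
\end{equation}

\begin{lemma}\label{lem:flag}
The triangulation $L$ is a flag simplicial complex.
\end{lemma}

\begin{proof}
The vertices of $L$ are the sectors into which the tree divides the neighborhoods of the vertices of $F$. The two copies of an edge of the tree share an endpoint only at a leaf, so $L$ has no double edges and is simplicial.

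Let $x,y,z$ be pairwise adjacent in $L$. Their images $\bar x,\bar y,\bar z$ span a triangle $\tau$ of $F$, and we must show that $x,y,z$ are the sectors which contain $\tau$. This is clear at both ends of any side of $\tau$ which is not in the tree, and there is such a side, say $\bar y\bar z$. If $x$ is not the sector containing $\tau$, then $\bar x\bar y$ and $\bar x\bar z$ belong to the tree, and $xy$ and $xz$ are their copies on the side away from $\tau$. Both copies of $\bar x\bar y$ then end at $y$, so $\bar y$ is a leaf, and likewise for $\bar z$. Since $xy$ and $xz$ bound the same sector $x$, the tree has no other edge at $\bar x$. So it has only three vertices, which is absurd.

Finally, four pairwise adjacent vertices of $L$ would give four in $F$.
\end{proof}

Let $W$ and $\widetilde K$ be the Coxeter group and the Davis complex of $L$. Let $G$ be the image of $W$ in $\mathrm{GL}_n(\Z/3^{12D}\Z)$ under the representation (C5). Each generator has norm at most $3$ as an operator on $\ell^1$, so an element of length at most $11D$ has matrix entries of size at most $3^{11D}$. Hence
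\begin{equation}\label{eq:girth}
\text{a non-trivial element of $W$ of length at most $11D$ is non-trivial in $G$.}
\end{equation}
In particular, the kernel of $W\to G$ acts freely on $\widetilde K$. The quotient is a finite cube complex $K$ with vertex set $G$. Distances between its vertices are measured in the $1$-skeleton, which is a simple graph. By a \emph{ball} of $K$ we mean the subcomplex made of the cells all of whose vertices are within a given distance of a given vertex. By \eqref{eq:girth}, closed edge paths of length at most $10D+1$ lift to closed paths, so
\begin{equation}\label{eq:lift}
\text{balls of radius $5D$ in $K$ lift to $\widetilde K$.}
\end{equation}

Now let $P$ be the regular right-angled hyperbolic $n$-gon, and label its sides by the vertices of $L$, in their order along $\partial L$. Take a copy $P_h$ of $P$ for each $h\in G$, and glue $P_h$ to $P_{hs}$ along their sides labeled $s$. The labels of consecutive sides commute, so four polygons meet at each corner. The result is a closed connected hyperbolic surface $X$. Its Euler characteristic is $|G|(1-n/4)$. It is orientable, because the matrices of neighboring polygons have opposite determinants, and so its genus is
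\begin{equation}\label{eq:genus}
g=1+\frac{|G|(n-4)}{8}.
\end{equation}
The same construction with $W$ in place of $G$ gives a regular cover $\widetilde X$ of $X$.

The cell decomposition of $X$ dual to the tiling has a vertex at the center of each polygon, an edge across each side, and a square around each corner. In this way we identify $X$ with a subcomplex of $K$, and $\widetilde X$ with its preimage in $\widetilde K$. The subcomplex $X$ consists of the \emph{whole} $1$-skeleton of $K$, together with the squares whose type is an edge of $\partial L$. We call these squares \emph{outer}, and the others \emph{inner}. From now on, cubes are $3$-dimensional. An outer square is a face of exactly one cube and an inner square of exactly two. There are $|G|n/4$ outer squares and $|G|f/8$ cubes in $K$.

\begin{lemma}\label{lem:distances}
Each point of $P$ is within $\log n$ of its center. If interior points of $P_a$ and $P_b$ are at distance less than $D$ in $X$, then $a$ and $b$ are at distance at most $2D$ in $K$.
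\end{lemma}

\begin{proof}
The circumradius $r$ of $P$ satisfies $\cosh r=\cot(\pi/n)\leq n/2$, so $r\leq\log n$.

In the tiling of the hyperbolic plane by copies of $P$, the sides form complete lines which are disjoint or orthogonal. Take two disjoint lines at minimal distance. Their common perpendicular segment is not crossed by a third line, since by minimality such a line would meet them both, and would be a second common perpendicular. So the segment lies in one polygon, and the two lines extend non-adjacent sides of it. If these sides are $j$ steps apart, the distance $d$ between the lines satisfies
\[
\cosh d=\frac{\sin^2(j\pi/n)}{\sin^2(\pi/n)}-1\geq 4\cos^2(\pi/n)-1\geq 2,
\]
so $d>1$. As no three lines meet pairwise, a geodesic segment of length at most $1$ crosses at most two lines, and one of length less than $D$ crosses at most $2D$.
\end{proof}

\subsection{Two properties of the filling}

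The first property is that $K$ stays close to $X$.

\begin{lemma}\label{lem:fillrad}
We have $\FR(X)\leq 14\log p$.
\end{lemma}

\begin{proof}
Consider a cube whose type is the positively oriented triangle $(s,t,u)$ of $L$, and let $h$ be one of its vertices. Orient the cube by the frame of its edges labeled $s,t,u$ leaving $h$, multiplied by the sign $\det h=\pm1$. Moving to a neighboring vertex reverses both one edge and the sign, so this is well defined. The two cubes which share an inner square have types of the form $(s,t,u)$ and $(t,s,u')$, so they induce opposite orientations on it. The boundary of the sum of all cubes is therefore an integral cycle with coefficient $\pm1$ on each outer square and $0$ on the others. It is a fundamental cycle of $X$.

Extend $\iota\colon X\to L^\infty(X)$ over the inner squares and then over the cubes, so that each cell $c$ is sent into the convex hull of $\iota(c\cap X)$. Fix a vertex $h$ of $c$. Each point of $c\cap X$ lies in a polygon $P_a$ where $a$ is a vertex of $c$, and so $a$ is at most three steps from $h$. By Lemma \ref{lem:distances}, the point is within $7\log n$ of the center of $P_h$. Balls of $L^\infty(X)$ are convex, so the image of $K$ lies within $7\log n\leq 14\log p$ of $\iota(X)$.
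\end{proof}

The second is a linear isoperimetric inequality.

\begin{lemma}\label{lem:iso}
Let $B$ be a finite set of cubes of $\widetilde K$. At least $2|B|$ squares are faces of exactly one cube of $B$.
\end{lemma}

\begin{proof}
The three faces of a cube which contain its shortest vertex are called \emph{lower}, and the other three \emph{upper}. Suppose that a square of type $\{s,t\}$ is an upper face of a cube of type $\{s,t,u\}$. By (C3), $u$ is then a descent of the shortest vertex of the square. This has two consequences.

First, a square is an upper face of at most one cube. Otherwise, by (C4), we would have triangles $\{s,t,u\}$ and $\{s,t,u'\}$ with $u$ adjacent to $u'$, hence four pairwise adjacent vertices in $L$.

Second, at most one lower face of a cube is an upper face of another cube. Let the cube be $w\langle s,t,u\rangle$ with $w$ shortest, and suppose that $w\langle s,t\rangle$ and $w\langle t,u\rangle$ are upper faces of cubes of types $\{s,t,u'\}$ and $\{t,u,s'\}$. Then $u'$ and $s'$ are descents of $w$, so they are equal or adjacent. But $u',s,u,s'$ project to four consecutive vertices of the cycle induced by the neighbors of the image of $t$ in $F$. This cycle has length $p\geq 7$, so the images of $u'$ and $s'$ are neither equal nor adjacent, a contradiction.

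By the first point, the cubes of $B$ have $3|B|$ distinct upper faces, and any of these which is shared with another cube of $B$ is a lower face of that cube. By the second, this happens at most $|B|$ times.
\end{proof}

\subsection{Cutting along small curves}

We now play Lemma \ref{lem:triangles} against Lemma \ref{lem:iso}.

\begin{proposition}\label{prop:main}
Let $\Gamma$ be a multicurve on $X$ whose curves all have diameter less than $D$, and whose pieces all lift to $\widetilde X$. Then
\[
p\leq 8000\,D^3\log p.
\]
\end{proposition}

\begin{proof}
All chains have coefficients in $\Z/2$. After a small isotopy, $\Gamma$ avoids the corners of the tiling and is transverse to its sides. Shrink the polygons slightly to obtain a family $\DD$ of disjoint disks, indexed by $G$, so that the itinerary of each curve is the sequence of polygons it passes through. The cycle $z(\gamma)$ is then given by a closed edge path of $K$. By Lemma \ref{lem:distances}, the vertices of this path are pairwise within $2D$ of each other.

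\medskip
\noindent{\it Filling the curves with few squares.}

A ball of radius $2D$ has at most $n^{2D+1}$ vertices. We can therefore color $G$ greedily with $k\leq n^{2D+1}$ colors, so that distinct vertices within $2D$ of each other have different colors. We have $\log k\leq 6D\log p$ and, by \eqref{eq:genus}, $24g+9|G|\leq 3|G|n$. So Lemma \ref{lem:triangles} provides a set $\TT$ of triangles with
\[
|\TT|\leq 18\,|G|\,n\,D\log p.
\]
We keep only the triangles which are used by some curve. Their vertices are pairwise within $2D$ of each other.

Choose, once and for all, a shortest edge path between each pair of vertices of $K$. Each triangle of $\TT$ becomes a closed path of length at most $6D$, which we base at one of the three vertices. By \eqref{eq:girth}, its label is trivial in $W$. By (C2), we can shorten it by replacing a subword $sxs$ with $x$, which pushes the path across one square for each letter of $x$. Repeating this, we fill the path with at most
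\[
(6D-2)+(6D-4)+\dots\leq 9D^2
\]
squares. Their vertices lie on closed paths of length at most $6D$ through the base point, and so are within $3D$ of it.

Let $\QQ$ be the set of all the squares used in this way. Then
\begin{equation}\label{eq:few}
|\QQ|\leq 162\,|G|\,n\,D^3\log p.
\end{equation}
For $\gamma\in\Gamma$, adding up the fillings of its triangles gives a $2$-chain $b(\gamma)$, supported on $\QQ$, with boundary $z(\gamma)$. Both $b(\gamma)$ and the itinerary of $\gamma$ lie in a ball of radius $5D$. By \eqref{eq:lift}, every lift of the itinerary to $\widetilde K$ bounds a lift of $b(\gamma)$.

\medskip
\noindent{\it Filling the pieces.}

Let $Y$ be a piece and $\widetilde Y$ a lift of it to $\widetilde X$. Let $c_Y$ be the sum of the outer squares of $\widetilde K$ centered at corners which lie in $\widetilde Y$. An edge appears in $\partial c_Y$ exactly when the dual side has one endpoint in $\widetilde Y$ and the other outside, that is when the boundary curves of $\widetilde Y$ cross this side an odd number of times in total. So $\partial c_Y$ is the sum of the lifted itineraries of the boundary curves of $Y$. Adding the corresponding lifts of the chains $b(\gamma)$ to $c_Y$, we obtain a finite $2$-cycle in $\widetilde K$. By (C1), it is the boundary of a finite set of cubes $B_Y$.

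Project the chains $B_Y$ to $K$ and add them up. Each corner of the tiling lies in exactly one piece, and each curve of $\Gamma$ occurs exactly twice as a boundary curve. So the boundary of the resulting $3$-chain is the sum of all the outer squares. This $3$-chain thus has coefficient $1$ on each cube with an outer face, and equal coefficients on cubes which share an inner square. The cubes around any vertex are arranged like the triangles of $L$, which is a connected surface with non-empty boundary, so all the coefficients are $1$. In particular, every cube of $K$ has a lift which belongs to some $B_Y$.

\medskip
\noindent{\it Counting.}

Say that a square of $K$ is \emph{blocked} if it is outer or belongs to $\QQ$, and that a square of $\widetilde K$ is blocked if its image is. In either complex, join two cubes if they share a square which is not blocked, and call the resulting connected components \emph{chunks}.

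All the squares of $\partial B_Y$ are blocked, so $B_Y$ is a union of chunks. It follows that each chunk $C$ of $K$ is covered by a finite chunk $B$ of $\widetilde K$, with the same number of cubes of $B$ above each cube of $C$. A square which is a face of exactly one cube of $B$ is blocked. So by Lemma \ref{lem:iso}, the cubes of $B$ have on average at least two blocked faces, and the same goes for the cubes of $C$. Summing over the chunks of $K$ gives
\[
2\cdot\frac{|G|f}{8}\leq\frac{|G|n}{4}+2|\QQ|.
\]
With \eqref{eq:nf} and \eqref{eq:few}, this yields
\[
\frac p6\leq\frac fn\leq 1+1296\,D^3\log p,
\]
and the proposition follows.
\end{proof}

\subsection{Width and pants decompositions}

It remains to check the lifting hypothesis in the two cases of interest, and to choose the parameters.

\begin{theorem}\label{thm:main}
Suppose that $p>8000\,D^3\log p$. Then $\UW(X)\geq D$, and every cut system of $X$ contains a curve of diameter at least $D$.
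\end{theorem}

\begin{proof}
Observe first that a closed curve of diameter less than $D$, simple or not, lifts to a closed curve of $\widetilde X$. Indeed, after a small perturbation it is homotopic in $X$ to the edge path which records the polygons it passes through. By Lemma \ref{lem:distances}, this path lies in a ball of radius $2D$, and \eqref{eq:lift} applies.

If $\UW(X)<D$, take the multicurve of Lemma \ref{lem:width}. Its curves have diameter less than $D$, and so do all closed curves in its pieces. The pieces therefore lift to $\widetilde X$, which contradicts Proposition \ref{prop:main}.

Now suppose that the curves of a cut system all have diameter less than $D$. Its only piece is a sphere with $2g$ holes, whose fundamental group is normally generated by the boundary curves. These curves lift, and the cover $\widetilde X\to X$ is regular, so the piece lifts. This again contradicts Proposition \ref{prop:main}.
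\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:widthintro} and \ref{thm:cutintro}]
Let $p$ be a large prime and set $D=\lceil p^{1/4}\rceil$, so that Theorem \ref{thm:main} applies. By \eqref{eq:genus}, we have $|G|\leq g\leq |G|n$.

Since $|G|\leq 3^{12Dn^2}$ and $n<p^2$, we have $\log g\leq 14Dp^4\leq p^{9/2}$ for large $p$. Hence
\[
D\geq p^{1/4}\geq(\log g)^{1/18}.
\]
This gives the lower bounds on the width and on cut systems, and every pants decomposition contains a cut system.

In the other direction, choose vertices of $L$ above $(0,1)$, $(2,1)$ and $(4,1)$. They are pairwise non-adjacent, so they generate a free product of three groups of order two. Thus $W$ has at least $2^{5D}$ elements of length at most $5D$, and by \eqref{eq:girth} their images in $G$ are distinct. So $\log g\geq D\geq p^{1/4}$. In particular the genus tends to infinity with $p$ and, by Lemma \ref{lem:fillrad},
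\[
\FR(X)\leq 14\log p\leq 56\log\log g. \qedhere
\]
\end{proof}

\end{document}
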